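# The Bombieri–Lang conjecture implies Chang's conjecture on squares, Hypothesis K\*, and the weak Manin conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Bombieri–Lang conjecture, which only asserts that certain sets of rational points are not Zariski dense, implies counting bounds with the conjectured exponents. It implies the conjectures of Chang and Ruzsa on sets of squares, and the Λ(2k) estimate for k-th powers with a loss of $N^\varepsilon$. The latter gives the asymptotic formula in Waring's problem with $2k+1$ variables. It also implies Bourgain's $L^8$ conjecture for the curve $(n,n^3)$, and the bound $B^{1+\varepsilon}$ predicted by Manin for every smooth Fano variety over $\mathbb Q$.

## 1. Results

Ramaré [Ra] proves Rudin-type inequalities for the squares, against the background of Rudin's Λ(p) problem [Ru]. We study that problem, its analogue for higher powers, and the point-counting problem behind both. We use one hypothesis.

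> **(BL)** If $V$ is a positive-dimensional variety of general type over a number field $F$, then $V(F)$ is not Zariski dense in $V$.

**Theorems A–D and their corollaries assume (BL), and nothing else that is unproved.** According to [P4], Alpöge announced a proof of (BL) on 7 December 2026. I have not seen that proof, and I treat (BL) as a hypothesis.

Throughout, $e(t)=e^{2\pi it}$ and $\varepsilon>0$ is arbitrary. Implied constants may depend on $\varepsilon$ and on the fixed polynomials and varieties.

### Squares

Let $E(A)$ be the number of solutions of $a+b=c+d$ in $A$.

**Theorem A.** *Assume (BL). For every finite set $A$ of perfect squares,*
$$E(A)\ll|A|^{2+\varepsilon},\qquad |A+A|\gg|A|^{2-\varepsilon},$$
*and for all complex coefficients $c_a$,*
$$\Big\|\sum_{a\in A}c_ae(a\theta)\Big\|_{L^4(\mathbb T)}\ll|A|^{\varepsilon}\|c\|_2 .$$

The first two bounds are the conjectures of Chang and Ruzsa [CG, Conjectures 4 and 5]. Under (BL), the energy exponents previously known were $11/4$ (Cilleruelo–Granville [CG]) and $8/3$ (Shkredov–Solymosi [SS]).

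The Λ(4) constant of the first $N$ squares was recently shown, unconditionally, to be of order $(\log N)^{1/4}$ [P1, P2]. This gives nothing when $|A|\le\log N$. Theorem A does not depend on the size of the squares.

### Higher powers

**Theorem B.** *Assume (BL). Let $P\in\mathbb Z[x]$ have degree $k\ge2$. Then*
$$\Big\|\sum_{|n|\le N}c_ne(P(n)\theta)\Big\|_{L^{2k}(\mathbb T)}\ll N^\varepsilon\|c\|_2 .$$
*Also*
$$\Big\|\sum_{|n|\le N}c_ne(n\theta_1+n^3\theta_2)\Big\|_{L^{8}(\mathbb T^2)}\ll N^\varepsilon\|c\|_2 .$$

For $P=x^k$ and constant coefficients, the first bound is Hypothesis K\* in Waring's problem. To my knowledge it is open for every $k\geq3$. For $k=3$, Hooley [Ho] and Heath-Brown [H2] derived it from analytic continuation and the Riemann hypothesis for certain Hasse–Weil $L$-functions.

The second bound is Bourgain's Strichartz conjecture for the periodic Airy equation. He proved the $L^6$ estimate [Bo]. See [LW, P3] for recent partial results.

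**Corollary 1.** *Assume (BL), and let $k\ge3$.*

1. *The Hardy–Littlewood asymptotic formula for sums of $s$ positive $k$-th powers holds for all $s\ge2k+1$.*
2. *$G(k)\le2k+1$ if $k$ is not a power of $2$, and $G(k)=4k$ if it is.*
3. *For large $x$, at least $x^{1-\varepsilon}$ integers up to $x$ are sums of $k$ positive $k$-th powers.*

Here $G(k)$ is the least $s$ such that every large integer is a sum of at most $s$ positive $k$-th powers. The best unconditional range I know for the asymptotic formula is $s\ge k^2-k+O(\sqrt k)$ [Wo]. A linear bound for $G(k)$ was obtained very recently [Di].

**Corollary 2.** *Assume (BL), and let $k\geq 2$. A nonconstant arithmetic progression of $N$ integers contains $O(N^{1/k+\varepsilon})$ perfect $k$-th powers, uniformly in the progression.*

For squares the unconditional exponent is $3/5$ [BZ]. Kravatskiy [Kr] deduced $O(\sqrt N)$ from the $abc$ conjecture, and [CMY] contains conditional bounds for $k\ge4$.

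### Rational points

For an ample line bundle $L$ on a smooth projective variety $Y$, put $a(L)=\inf\{t: K_Y+tL\text{ is big}\}$. Let $H_L$ be an associated multiplicative height.

**Theorem C.** *Assume (BL). Let $Y/\mathbb Q$ be smooth, projective and geometrically irreducible, and let $L$ be ample. For each $\varepsilon>0$ there is a dense open $U\subset Y$ with*
$$\#\{y\in U(\mathbb Q):H_L(y)\le B\}\ll B^{\max(a(L),1)+\varepsilon}.$$
*In particular, if $Y$ is Fano and $L=-K_Y$, the bound is $B^{1+\varepsilon}$.*

This is the Batyrev–Manin upper bound [BM], or weak Manin conjecture, whenever $a(L)\ge1$. It was known for special classes, such as toric varieties, flag varieties, and complete intersections in many variables. McKinnon [Mc] deduced the K3 case, where $a(L)=0$, from Vojta's conjecture.

On a smooth cubic surface, Theorem C gives $O(B^{1+\varepsilon})$ points off the lines, since every other curve contributes $O(B^{1+\varepsilon})$ [H3]. The unconditional exponents I know are $12/7$ in general [Sa], and $4/3$ when there are three coplanar rational lines [H1].

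### The counting theorem

Let $F/\kappa$ be a finitely generated extension in characteristic zero. Let $\varphi=(\varphi_1,\dots,\varphi_n)$ be a tuple in $F$ such that $F/\kappa(\varphi)$ is finite. A *good model* is a smooth projective model $Z$ of $F/\kappa$ such that:

- $(1:\varphi):Z\to\mathbb P^n$ is a morphism;
- the pullback $H$ of the hyperplane at infinity has simple normal crossings support $\Delta$.

Good models exist by Hironaka's theorem, and $H$ is big. For rational $\rho\ge0$, say that $(F/\kappa,\varphi)$ *admits exponent $\rho$* if $K_Z+\Delta+\rho H$ is $\mathbb Q$-linearly equivalent to an effective divisor. Section 2 shows that this does not depend on $Z$.

**Theorem D.** *Assume (BL). Let $X$ be an irreducible affine variety over $\mathbb Q$. Let $f:X\to\mathbb A^s$ and $\varphi:X\to\mathbb A^n$ be morphisms such that $(\mathbb Q(X)/\mathbb Q(f),\varphi)$ admits exponent $\rho$. For each $\varepsilon>0$ there are a nonzero $R\in\mathbb Q[X]$ and a constant $C$ such that, for all $b\in\mathbb Q^s$ and $N\ge1$,*
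$$\#\{x\in X(\mathbb Q): f(x)=b,\ R(x)\ne0,\ \varphi(x)\in\mathbb Z^n\cap[-N,N]^n\}\le CN^{\rho+\varepsilon}.$$

The idea is as follows. Let $S$ be the set being counted on a fibre $Y$. Cutting $Y^m$ by $r=\lfloor\rho m\rfloor+2$ general integer linear forms produces varieties of general type. Under (BL), each has boundedly many rational points outside an exceptional set. The forms take only $O(N^r)$ values on $S^m$, so $|S|^m\ll N^{\rho m+2}$, and $m$ is arbitrary. The work lies in controlling the exceptional sets.

The passage from (BL) to uniform bounds is due to Caporaso–Harris–Mazur [CHM], Abramovich–Voloch [AV] and Abramovich [Ab]. Our use of ultraproducts to arrange general position is in the style of work on the Elekes–Szabó problem [BB].

We do not remove the $\varepsilon$. In particular, we do not prove Rudin's conjecture that the squares form a Λ(p) set for $p<4$.

## 2. Birational lemmas

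All fields have characteristic zero. A finitely generated extension $F/\kappa$ is *of general type* if the geometric components of a smooth projective model have big canonical class. Finite extensions count as being of general type.

A *place* of $F/\kappa$ is a valuation $v=\operatorname{ord}_E$, where $E$ is a prime divisor on some smooth projective model. For a nonzero rational $q$-canonical form $\omega$ and a tuple $\varphi$ as above, put
$$\lambda_\omega(v)=1+\frac{\operatorname{ord}_E\omega}{q},\qquad h(v)=\max(0,-v(\varphi_1),\dots,-v(\varphi_n)).$$
We use three standard facts.

**(a)** Let $u_1,\dots,u_d$ be a transcendence basis and $\eta=du_1\wedge\dots\wedge du_d$. Then $\lambda_\eta(v)\ge\sum v(u_i)$, because $\bigwedge du_i/u_i$ has at most simple poles. If all $v(u_i)\ge0$, then also $\lambda_\eta(v)\ge1$.

**(b)** If $F'/F$ is finite, each place $v'$ of $F'/\kappa$ restricts to $ev$, for a place $v$ of $F/\kappa$ and an integer $e\geq1$. We have $h(v')=eh(v)$, and the Hurwitz formula gives $\lambda_\omega(v')=e\lambda_\omega(v)$.

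**(c)** On a smooth projective model $Z$,
$$\lambda_\omega(v)=a_Z(v)+v(\operatorname{div}_Z\omega)/q .$$
The log discrepancy $a_Z(v)$ is at least $1$. It is also at least $v(\Delta)$ for every reduced simple normal crossings divisor $\Delta$.

On a good model, $v(H)=h(v)$. By (c), the inequality $\operatorname{div}(\omega)/q+\Delta+\rho H\ge0$ is therefore equivalent to the following condition on all places:
$$\lambda_\omega(v)\ge1\ \text{ if }h(v)=0,\qquad \lambda_\omega(v)\ge-\rho h(v)\ \text{ if }h(v)>0.\tag{1}$$
So exponent $\rho$ is admitted exactly when some $\omega$ satisfies (1).

Since $H$ is big, $K_Z$ is big exactly when $K_Z-cH$ is $\mathbb Q$-effective for some rational $c>0$. Hence $F/\kappa$ is of general type exactly when, for some $\omega$ and some $c>0$,
$$\lambda_\omega(v)\ge1+c\,h(v)\quad\text{for all places }v.\tag{2}$$

Both properties pass to subvarieties through a generic point. We state this in terms of fields.

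**Lemma 1.** *Let $\kappa_1/\kappa$ be finitely generated, and let $w$ be a finite tuple in an extension of $\kappa_1$. If $(\kappa(w)/\kappa,\varphi)$ admits exponent $\rho$, so does $(\kappa_1(w)/\kappa_1,\varphi)$. If $\kappa(w)/\kappa$ is of general type, so is $\kappa_1(w)/\kappa_1$.*

*Proof.* For the second assertion take $\varphi=w$. Choose a transcendence basis $\tau$ of $\kappa_1(w)/\kappa(w)$ consisting of elements of $\kappa_1$, and put $\kappa'=\kappa(\tau)$.

A good model of $\kappa(w)/\kappa$ base-changes to a good model of $\kappa'(w)/\kappa'$. So the latter extension has the property in question.

The field $F=\kappa_1(w)$ is finite over $\kappa'(w)$. By (b), some $q$-canonical form $\omega$ of $F/\kappa'$ satisfies (1), respectively (2).

Let $\eta$ be a nonzero top-degree form of $\kappa_1/\kappa'$. Write $\omega=\omega'\otimes\eta^{\otimes q}$, where $\omega'$ is a $q$-canonical form of $F/\kappa_1$. Any smooth model of $F/\kappa_1$ spreads out to a smooth family over a smooth $\kappa'$-variety on which $\eta$ is regular and nowhere zero. So each place $v$ of $F/\kappa_1$ is a place of $F/\kappa'$, with $\lambda_{\omega'}(v)=\lambda_\omega(v)$. Thus $\omega'$ satisfies the required inequalities. ∎

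**Lemma 2.** *Let $Y/\kappa$ be geometrically irreducible, and suppose $(\kappa(Y)/\kappa,\varphi)$ admits exponent $\rho$. Let $\Phi$ be the tuple of $mn$ functions on $Y^m$ obtained by applying $\varphi$ to each factor. If $r>\rho m+1$, there is an integer $r\times mn$ matrix $M$ such that $\kappa(Y^m)/\kappa(M\Phi)$ is of general type.*

*Proof.* If $r\ge m\dim Y$, a general $M$ makes the extension finite. Assume $r<m\dim Y$.

Take a good model $\overline Y$ and a $q$-canonical form $\omega$ satisfying (1). Let $H_i,\Delta_i$ be the pullbacks of $H,\Delta$ from the $i$-th factor of $\overline Y^m$. The external product $\Omega$ of $m$ copies of $\omega$ satisfies
$$\operatorname{div}(\Omega)/q\ge-\sum_i\Delta_i-\rho\sum_iH_i,$$
and $\sum\Delta_i$ has simple normal crossings.

For a place $v$ of $\kappa(Y^m)/\kappa$, the function $h$ attached to $\Phi$ is $h(v)=\max_iv(H_i)$. Fact (c) gives $\lambda_\Omega(v)\ge-\rho m\,h(v)$, and $\lambda_\Omega(v)\ge1$ when $h(v)=0$. So $(\kappa(Y^m)/\kappa,\Phi)$ admits exponent $\rho m$.

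Now let $(Z,H,\Delta)$ be a good model for this pair. Since $\Delta\le H$, there is an effective $\mathbb Q$-divisor $G$ with
$$K_Z+(\rho m+1)H\sim_{\mathbb Q}G.$$
The equations $M\Phi=c$ define $r$ members of a base-point-free subsystem of $|H|$. By Bertini's theorem, for $(M,c)$ in a dense open set their intersection $W$ is smooth and nonempty, of codimension $r$. We may also require that no geometric component of $W$ lies in $H$, in $\operatorname{Supp}G$, or in the locus where $Z\to\mathbb P^{mn}$ is not quasi-finite. Adjunction gives
$$K_W\sim_{\mathbb Q}G|_W+(r-\rho m-1)H|_W,$$
which is big on every geometric component.

Integer matrices are Zariski dense. So we can choose $M$ integral with $(M,c)$ in this open set for generic $c$. The corresponding $W$ is a model of $\kappa(Y^m)/\kappa(M\Phi)$. ∎

## 3. Uniformity

We use Abramovich's fibred power theorem [Ab, Theorem 0.1]:

> Let $\mathcal W\to T$ be a smooth projective family of positive-dimensional complex varieties of general type, with $T$ irreducible. Then some fibred power $\mathcal W^n_T$ has a dominant rational map to a positive-dimensional variety of general type.

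If the family is defined over $\mathbb Q$, the map and its target can be taken over a number field. To see this, spread them out over a finitely generated $\overline{\mathbb Q}$-algebra and specialise at a general closed point.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$, and let $\mathbb K=\mathbb Q^{\mathbb N}/\mathcal U$. "Almost all $j$" refers to $\mathcal U$. A polynomial relation holds in $\mathbb K$ exactly when it holds for almost all $j$. In particular, $\mathbb Q$ is algebraically closed in $\mathbb K$.

Recall also that an irreducible variety with a Zariski dense set of rational points is geometrically irreducible.

**Lemma 3.** *Assume (BL). Let $\kappa\subset\mathbb K$ be finitely generated. Let $W/\kappa$ be geometrically irreducible, of positive dimension and of general type. Then $W(\mathbb K)$ is not dense in $W_{\mathbb K}$.*

*Proof.* We may take $W$ smooth and projective. Spread it out to a smooth projective family $\mathcal W\to T$ of geometrically irreducible varieties of general type, with $\mathbb Q(T)=\kappa$. The base $T$ is geometrically irreducible, since $\mathbb Q$ is algebraically closed in $\kappa$.

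By Abramovich's theorem and (BL), for some $n$ all $\mathbb Q$-points of $\mathcal W^n_T$ lie in a proper closed subset defined over $\mathbb Q$. The same subset then contains all $\mathbb K$-points. It does not contain the generic fibre $W^n$. So $W(\mathbb K)^n$ is not dense in $W_{\mathbb K}^n$, and the lemma follows. ∎

The next statement is a variant of the uniformity theorems of [AV].

**Proposition 4.** *Assume (BL). Let $X/\mathbb Q$ be an irreducible affine variety and $f:X\to\mathbb A^s$ a morphism, with $\mathbb Q(X)/\mathbb Q(f)$ of general type. There are a nonzero $R\in\mathbb Q[X]$ and a constant $C$ such that each fibre of $f$ has at most $C$ rational points with $R\ne0$.*

*Proof.* Enumerate the nonzero elements of $\mathbb Q[X]$, and let $R_j$ be the product of the first $j$. If the proposition fails, there are finite sets $S_j\subset X(\mathbb Q)$ with $|S_j|\ge j$, on which $R_j\ne0$ and $f$ is constant.

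Their ultraproduct $S\subset X(\mathbb K)$ is infinite, and $f$ takes a single value $b$ on it. Every point of $S$ is a generic point of $X$ over $\mathbb Q$.

Let $W$ be a positive-dimensional irreducible component of the Zariski closure of $S$ over $\mathbb K$. Then $S\cap W$ is dense in $W$, so $W$ is geometrically irreducible. It is defined over a finitely generated field $\kappa_1$ with $\mathbb Q(b)\subset\kappa_1\subset\mathbb K$.

Let $w$ be a generic point of $W$ over $\mathbb K$. It specialises to a point of $S$, so it is a generic point of $X$ over $\mathbb Q$. Also $f(w)=b$. Therefore
$$\mathbb Q(w)/\mathbb Q(b)\ \cong\ \mathbb Q(X)/\mathbb Q(f).\tag{3}$$
By Lemma 1, $\kappa_1(w)/\kappa_1$ is of general type. This contradicts Lemma 3. ∎

## 4. Proof of Theorem D

Suppose the theorem fails for some $\varepsilon$, and let $R_j$ be as above. There are then $N_j\ge1$ and finite sets $S_j\subset X(\mathbb Q)$ with $|S_j|\ge jN_j^{\rho+\varepsilon}$. On $S_j$, the map $f$ is constant, $R_j\ne0$, and $\varphi$ takes values in $\mathbb Z^n\cap[-N_j,N_j]^n$.

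Let $S$ be the ultraproduct. Again all its points are generic over $\mathbb Q$, and $f$ takes a single value $b$ on $S$.

**Step 1: a minimal subvariety.** Let $V\subset X_{\mathbb K}$ be closed. Representatives for the coefficients of its equations define closed sets $V_j\subset X$. Put
$$\mu(V)=\lim_{\mathcal U}\frac{|S_j\cap V_j|}{|S_j|}.$$
This depends only on $S\cap V$, and it is finitely subadditive.

Choose a minimal closed set $Y$ with $\mu(Y)>0$. By minimality, $Y$ is irreducible and $S\cap Y$ is dense in $Y$. So $Y$ is geometrically irreducible, and $f=b$ on $Y$.

Replace $S_j$ by $S_j\cap Y_j$. Now $\mu(Y)=1$, every proper closed subset of $Y$ has $\mu=0$, and still
$$\lim_{\mathcal U}|S_j|/N_j^{\rho+\varepsilon}=\infty.\tag{4}$$

Let $Y$ be defined over $\kappa_1=\mathbb Q(t)$, where $t=(t_j)$ is a finite tuple in $\mathbb K$ that includes $b$. A generic point of $Y$ satisfies (3), for the same reason as before. By Lemma 1, $(\kappa_1(Y)/\kappa_1,\varphi)$ admits exponent $\rho$.

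**Step 2: general position in powers.** *If a polynomial $G=(G_j)$ over $\mathbb K$ is not identically zero on $Y^m$, then the proportion of $S_j^m$ on which $G_j$ vanishes tends to $0$ along $\mathcal U$.*

For $m=1$ this is Step 1. For $m>1$, choose $y_0\in Y(\mathbb K)$ such that $g=G(\cdot,y_0)$ is not identically zero on $Y^{m-1}$. By induction, we may discard the $u\in S_j^{m-1}$ with $g_j(u)=0$.

Among the remaining $u$, choose $u_j$ to maximise the number of zeros of $G_j(u_j,\cdot)$ in $S_j$. The point $u=(u_j)$ has $G(u,y_0)\ne0$. So $G(u,\cdot)$ cuts out a proper closed subset of $Y$, which has $\mu=0$. This proves the claim.

**Step 3: counting.** Fix $m\ge2/\varepsilon$ and put $r=\lfloor\rho m\rfloor+2$. Then
$$\rho m+1<r\le(\rho+\varepsilon)m.$$
Take the integer matrix $M$ given by Lemma 2.

Let $w$ be a generic point of $Y^m$ over $\kappa_1$. Let $X'$ be the affine $\mathbb Q$-variety with generic point $(t,w)$, and put $f'(t,w)=(t,M\Phi(w))$. The extension $\mathbb Q(X')/\mathbb Q(f')$ is $\kappa_1(Y^m)/\kappa_1(M\Phi)$, which is of general type. Let $R'$ and $C'$ be given by Proposition 4.

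For almost all $j$ we have $\{t_j\}\times S_j^m\subset X'(\mathbb Q)$. The polynomial $R'(t,\cdot)$ is not identically zero on $Y^m$. By Step 2, for almost all $j$ at least half of these points have $R'\ne0$.

On these points $M\Phi$ is an integer vector of size $O(N_j)$, with a constant independent of $j$. So $f'$ takes $O(N_j^r)$ values. Each value is taken at most $C'$ times where $R'\neq0$. Hence
$$|S_j|^m\ll N_j^r\le N_j^{(\rho+\varepsilon)m}$$
for almost all $j$. This contradicts (4). ∎

## 5. Proof of Theorem C

Choose $d$ such that $L^d$ is very ample, and a basis $s_1,\dots,s_n$ of its sections. Each $s_i$ defines a function $\varphi_i$ on the total space of $L^{-1}$, homogeneous of degree $d$ along the fibres. The map $\varphi$ is generically finite onto its image.

**The exponent.** Complete the total space to a $\mathbb P^1$-bundle $p:Z\to Y$, with zero section $E_0$ and section at infinity $E_\infty$. This is a good model, with
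$$H=dE_\infty,\quad\Delta=E_\infty,\quad K_Z\sim p^*K_Y-E_0-E_\infty,\quad E_\infty\sim E_0+p^*L.$$
For rational $\tau>\max(a(L),1)$, the class
$$K_Z+\Delta+\tfrac{\tau}{d}H\sim_{\mathbb Q}p^*(K_Y+\tau L)+(\tau-1)E_0$$
is $\mathbb Q$-effective. So exponent $\tau/d$ is admitted.

**Lifting points.** Choose an integer $D\geq1$ such that $Y$ and $L$ have a projective model over $\mathbb Z[1/D]$ on which the $s_i$ generate $L^d$. A point $y\in Y(\mathbb Q)$ extends to a section of this model. The pullback of $L^{-1}$ along the section is free, because $\mathbb Z[1/D]$ is a principal ideal domain.

A generator $x$ has $\varphi(x)=u\mathbf z$, where $u$ is a unit of $\mathbb Z[1/D]$ and $\mathbf z$ is a primitive integer vector. Rescaling $x$ by a unit multiplies $u$ by a $d$-th power. So we may assume that $u$ is an integer dividing $D^d$. Since $|\mathbf z|\asymp H_L(y)^d$, we have found a nonzero lift $x$ of $y$ with
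$$\varphi(x)\in\mathbb Z^n,\qquad|\varphi(x)|\ll H_L(y)^d.$$

**Counting.** Let $Y_0\subset Y$ be a dense affine open set on which $L$ is trivial. Apply Theorem D to the part $X=Y_0\times\mathbb A^1$ of the total space, with $f$ constant. The resulting $R$ is a polynomial in the fibre coordinate, of some degree $\delta$. Let $U\subset Y_0$ be the set where its leading coefficient is nonzero.

For $y\in U(\mathbb Q)$, one of the lifts $x,2x,\dots,(\delta+1)x$ has $R\ne0$. So the number of such $y$ with $H_L(y)\le B$ is $O((B^d)^{\tau/d+\varepsilon})$. Taking $\tau$ close to $\max(a(L),1)$ and renaming $\varepsilon$ finishes the proof. ∎

## 6. Proof of Theorem B and the corollaries

We treat two cases together: $\gamma=P$ with $D=k$, and $\gamma(x)=(x,x^3)$ with $D=4$.

**Proposition 5.** *Assume (BL). Fix signs $\sigma_1,\dots,\sigma_D$ and $\varepsilon>0$. There is a nonzero $R\in\mathbb Q[x_1,\dots,x_D]$ such that, uniformly in $b$,*
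$$\#\Big\{x\in\mathbb Z^D\cap[-N,N]^D:\ \sum_i\sigma_i\gamma(x_i)=b,\ R(x)\ne0\Big\}\ll N^\varepsilon.$$

For $\gamma=x^k$, this is Hardy and Littlewood's Hypothesis K away from one hypersurface. Mahler's counterexample for cubes shows that something must be removed.

*Proof.* Take $X=\mathbb A^D$, $f=\sum\sigma_i\gamma(x_i)$ and $\varphi=\mathrm{id}$. By Theorem D, it suffices to show that exponent $0$ is admitted. The affine generic fibre is smooth, by generic smoothness. Let $Z$ be its projective closure.

If $\gamma=P$, then $Z$ is a hypersurface of degree $k$ in $\mathbb P^k$. Its section at infinity is the smooth hypersurface $\sum\sigma_ix_i^k=0$. So $Z$ is smooth, $\Delta=H$ is smooth, and $K_Z+\Delta\sim0$.

If $\gamma=(x,x^3)$, absorb the signs into the variables. Over the generic value $(t_1,t_3)$, the variety $Z$ is the cubic surface
$$\sum_{i=1}^4x_i^3=\frac{t_3}{t_1^3}\Big(\sum_{i=1}^4x_i\Big)^3\quad\text{in }\mathbb P^3,$$
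and $H$ is cut out by $\sum x_i=0$. Along $H$ the gradient is $(3x_i^2)_i\ne0$, so $Z$ is smooth. The divisor $H$ is the triangle $(x_1+x_2)(x_1+x_3)(x_2+x_3)=0$. It has simple normal crossings, and again $K_Z+\Delta\sim0$. ∎

*Proof of Theorem B.* For $A\subset\mathbb Z\cap[-N,N]$, let $J(A)$ count the $z\in A^{2D}$ with
$$\gamma(z_1)+\dots+\gamma(z_D)-\gamma(z_{D+1})-\dots-\gamma(z_{2D})=0.$$
For **every** $D$-element set $I\subset\{1,\dots,2D\}$, take the polynomial $R_I$ that Proposition 5 gives for the corresponding signs.

There are $O(N^\varepsilon|A|^D)$ solutions with $R_I(z_I)\ne0$ for some $I$. Indeed, we fix the $D$ coordinates outside $I$ and apply the proposition.

The other solutions lie on the fixed algebraic set
$$V=\{z: R_I(z_I)=0\text{ for all }I\}.$$
No $D$ coordinates are algebraically independent on any component of $V$, so $\dim V\le D-1$. A fixed variety of dimension $d$ has $O(|A|^d)$ points with all coordinates in $A$. (Slice each component by a nonconstant coordinate and induct, using Bézout's theorem.) Hence
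$$J(A)\ll N^\varepsilon|A|^D.\tag{5}$$

Now normalise $\|c\|_2=1$. The terms with $|c_n|\le1/N$ contribute $O(1)$ to the supremum norm. Split the others into $O(\log 2N)$ classes $A=\{n:t<|c_n|\le2t\}$. By orthogonality and (5), the sum over one class has $L^{2D}$ norm at most
$$2tJ(A)^{1/2D}\ll N^\varepsilon t|A|^{1/2}\le N^\varepsilon.$$
Summing over the classes proves the theorem. ∎

*Proof of Corollary 1.* Put $N=n^{1/k}$ and $g(\theta)=\sum_{1\le x\le N}e(x^k\theta)$. Theorem B gives $\int|g|^{2k}\ll N^{k+\varepsilon}$. Part 3 follows by Cauchy–Schwarz.

Use the major and minor arcs of [Va, §4.4]. For $s\ge\max(5,k+1)$, the major arcs contribute
$$\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\,\mathfrak S(n)\,n^{s/k-1}+O(n^{s/k-1-\delta})$$
to the number of representations of $n$, for some $\delta>0$ [Va, Theorem 4.4].

On the minor arcs, Weyl's inequality gives $|g|\ll N^{1-\eta}$ for some $\eta>0$. For $s\ge2k+1$ they therefore contribute $O(N^{s-k-\eta+\varepsilon})$. This proves part 1.

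We have $\mathfrak S(n)\gg1$ for $s\ge4k$ when $k$ is a power of $2$, and for $s\ge3k/2$ otherwise [Va, Theorem 4.6]. Part 2 follows, using the classical congruence bound $G(k)\ge4k$ for $k=4,8,16,\dots$. ∎

*Proof of Corollary 2.* Let $T$ be an irreducible closed subvariety of the affine variety $\{(a,q):q\ne0\}$. Take $X=T\times\mathbb A^1$, with $f$ the projection and $\varphi=(x^k-a)/q$. The good model is $\mathbb P^1$, with $H=k[\infty]$, so exponent $1/k$ is admitted.

The function $R$ from Theorem D is a nonzero polynomial in $x$ with coefficients in $\mathbb Q[T]$. For $(a,q)$ outside a proper closed subset of $T$, it has $O(1)$ roots. For those $(a,q)$, there are $O(N^{1/k+\varepsilon})$ integers $1\le n\le N$ with $a+qn$ a $k$-th power. Induction on $\dim T$ handles the remaining $(a,q)$. ∎

## 7. Proof of Theorem A

Here we have no bound on the size of the squares, so linear forms cannot be used. We use chains of additive quadruples instead.

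Fix $\ell\ge2$. Let $X$ be the cover of the affine space with coordinates $n_0,\dots,n_\ell,y_1,\dots,y_\ell$ given, for $1\le i\le\ell$, by
$$x_{i1}^2=y_i,\quad x_{i2}^2=y_i+n_{i-1},\quad x_{i3}^2=y_i+n_i,\quad x_{i4}^2=y_i+n_{i-1}+n_i.$$
The $4\ell$ linear forms on the right are pairwise nonproportional, hence independent modulo squares. So $\mathbb Q[X]$ is a domain, finite and free over $\mathbb Q[n,y]$.

**Lemma 6.** *The extension $\mathbb Q(X)/\mathbb Q(n_0,n_\ell)$ is of general type.*

*Proof.* We verify (2) with $c=1$, $\varphi=(x_{ij})$ and
$$\omega=\frac{dn_1\wedge\dots\wedge dn_{\ell-1}\wedge dy_1\wedge\dots\wedge dy_\ell}{\prod_{i,j}x_{ij}}.$$
Let $v$ be a place and put $\sigma_i=-v(n_i)$. Then $\sigma_0=\sigma_\ell=0$.

For each $i$, list the valuations of the four squares $x_{ij}^2$ in decreasing order. The relation $x_{i1}^2+x_{i4}^2=x_{i2}^2+x_{i3}^2$ forces the minimum to occur at least twice. So the list has the form
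$$\alpha_i\ge\beta_i\ge-m_i=-m_i.$$
Both $n_{i-1}$ and $n_i$ are differences of these squares, so $m_i\ge\max(\sigma_{i-1},\sigma_i)$. Also $2h(v)=\max(0,m_1,\dots,m_\ell)$.

In the numerator of $\omega$, replace each $y_i$ by a square $x_{ij}^2$ of valuation $\alpha_i$. This does not change the form. Fact (a) gives $\lambda_\omega(v)\ge\Sigma$, where
$$
\begin{aligned}
\Sigma&=-\sum_{i=1}^{\ell-1}\sigma_i+\sum_{i=1}^\ell\Big(m_i+\frac{\alpha_i-\beta_i}2\Big)\\
&=\sum_{i=1}^\ell\Big(\big[m_i-\max(\sigma_{i-1},\sigma_i)\big]+\frac{|\sigma_i-\sigma_{i-1}|}2+\frac{\alpha_i-\beta_i}2\Big).
\end{aligned}
$$
All three terms in the last summand are nonnegative. Since $\sigma_0=\sigma_\ell=0$, we have $\frac12\sum|\sigma_i-\sigma_{i-1}|\ge\max|\sigma_i|$. Thus $\Sigma\ge m_i$ for every $i$, and so $\Sigma\ge2h(v)$. This proves (2) when $h(v)\ge1$.

Suppose $h(v)=0$. We need $\lambda_\omega(v)\ge1$. Since $\lambda_\omega(v)$ is an integer, only the case $\Sigma=0$ remains. In that case $\sigma_i=m_i=0$ and $\alpha_i=\beta_i$ for all $i$.

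If every $\alpha_i=0$, then all the $x_{ij}$, $y_i$ and $n_i$ are units, and the second part of (a) applies.

Otherwise, for some $i$, two of the four squares have positive valuation. Their difference is not $\pm n_{i-1}$ or $\pm n_i$, since those are units. So $v(n_{i-1}\pm n_i)>0$ for some sign. Because $\ell\ge2$, one of $n_{i-1},n_i$ occurs in the numerator of $\omega$. Replace it there by $n_{i-1}\pm n_i$, which changes $\omega$ by at most a sign. Fact (a) now gives
$$\lambda_\omega(v)\ge\Sigma+v(n_{i-1}\pm n_i)\ge1.\qquad∎$$

Apply Proposition 4 with $f=(n_0,n_\ell)$. Let $R_0\in\mathbb Q[n,y]$ be the norm of the resulting $R$. It is a nonzero polynomial, of some degree $\delta$. We obtain:

> **(∗)** Given $n_0,n_\ell$, there are at most $C$ rational sequences $(n_0,y_1,n_1,\dots,y_\ell,n_\ell)$ with $R_0\ne0$ for which all $4\ell$ linear forms are squares.

Both $C$ and $\delta$ depend only on $\ell$.

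**Pruning.** Let $A$ be a finite set of squares. Let $\Pi$ be the set of triples $(y,n,n')$ with
$$y,\quad y+n,\quad y+n',\quad y+n+n'\ \in A.$$
Then $|\Pi|=E(A)$. Put $T=E(A)/(9|A|^2)$. The two maps
$$(y,n,n')\mapsto(y,n',n),\qquad(y,n,n')\mapsto(y+n',n,-n')$$
generate a group of order $8$ acting on $\Pi$.

Whenever a pair $(y,n)$ has at least one but fewer than $T$ completions $n'$, delete those triples and their orbits. Repeat as long as possible. There are at most $|A|^2$ pairs, and each is treated at most once. So at most $8T|A|^2<|\Pi|$ triples are deleted. The remaining set $\Pi'$ is nonempty and invariant, and it has three properties:

1. Every pair $(y,n)$ that occurs has at least $T$ completions $n'$.
2. Every $n$ that occurs as a second coordinate does so with at least $T$ values of $y$, by the second symmetry.
3. Every third coordinate also occurs as a second coordinate, by the first symmetry.

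**Counting chains.** Choose $n_0,y_1,n_1,\dots,y_\ell,n_\ell$ in this order, so that $(y_i,n_{i-1},n_i)\in\Pi'$ for each $i$. By properties 1–3, there are at least $T$ choices at each step. At each step, discard the at most $\delta$ values that would make $R_0$ vanish identically in the remaining variables.

Suppose $T>\delta$, and fix one admissible $n_0$. It extends to at least $(T-\delta)^{2\ell}$ sequences with $R_0\ne0$. The last term $n_\ell$ lies in $A-A$, so (∗) gives
$$(T-\delta)^{2\ell}\le C|A|^2.$$
Whether or not $T>\delta$, we conclude that
$$E(A)\ll_\ell|A|^{2+1/\ell}.$$
Since $\ell$ is arbitrary, this proves the energy bound.

The sumset bound follows from $|A|^4\le E(A)\,|A+A|$. The $L^4$ bound follows from the dyadic decomposition after (5), with threshold $1/|A|$ and the energy bound applied to each class. ∎

## References

- [Ab] D. Abramovich, *A high fibered power of a family of varieties of general type dominates a variety of general type*, Invent. Math. 128 (1997).
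- [AV] D. Abramovich, J. F. Voloch, *Lang's conjectures, fibered powers, and uniformity*, New York J. Math. 2 (1996).
- [BB] M. Bays, E. Breuillard, *Projective geometries arising from Elekes–Szabó problems*, Ann. Sci. Éc. Norm. Supér. 54 (2021).
- [BM] V. Batyrev, Yu. Manin, *Sur le nombre des points rationnels de hauteur borné des variétés algébriques*, Math. Ann. 286 (1990).
- [Bo] J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations II*, Geom. Funct. Anal. 3 (1993).
- [BZ] E. Bombieri, U. Zannier, *A note on squares in arithmetic progressions II*, Rend. Lincei Mat. Appl. 13 (2002).
- [CG] J. Cilleruelo, A. Granville, *Lattice points on circles, squares in arithmetic progressions and sumsets of squares*, arXiv:math/0608109.
- [CHM] L. Caporaso, J. Harris, B. Mazur, *Uniformity of rational points*, J. Amer. Math. Soc. 10 (1997).
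- [CMY] E. Croot, J. Mao, C. H. Yip, *Hilbert cubes in sets with arithmetic properties*, arXiv:2603.14654.
- [Di] R. Dietmann, *A linear bound in Waring's problem*, arXiv:2611.29821.
- [H1] D. R. Heath-Brown, *The density of rational points on cubic surfaces*, Acta Arith. 79 (1997).
- [H2] D. R. Heath-Brown, *The circle method and diagonal cubic forms*, Phil. Trans. R. Soc. A 356 (1998).
- [H3] D. R. Heath-Brown, *The density of rational points on curves and surfaces*, Ann. of Math. 155 (2002).
- [Ho] C. Hooley, *On Hypothesis K\* in Waring's problem*, in Sieve Methods, Exponential Sums, and their Applications in Number Theory, Cambridge, 1997.
- [Kr] A. Kravatskiy, *Rudin's conjecture on squares in arithmetic progressions from the abc conjecture*, arXiv:2611.37753.
- [LW] X. Lai, H. Wu, *An improved estimate for discrete $L^8$ restriction on the cubic curve*, arXiv:2611.32210.
- [Mc] D. McKinnon, *Vojta's conjecture implies the Batyrev–Manin conjecture for K3 surfaces*, Bull. Lond. Math. Soc. 43 (2011).
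- [P1] *Sharp Λ(4) for squares*, arXiv:2612.12411.
- [P2] *Fourth moments of trigonometric polynomials with square frequencies*, arXiv:2612.14403.
- [P3] *Sharp $L^9$ and high-amplitude $L^8$ estimates for two-dimensional cubic Weyl sums with general coefficients*, arXiv:2612.07774.
- [P4] *On Serre's uniformity question and the Bombieri–Lang conjecture*, arXiv:2612.13015.
- [Ra] O. Ramaré, *Rudin inequality, Chang theorem, primes and squares*, arXiv preprint, January 2025.
- [Ru] W. Rudin, *Trigonometric series with gaps*, J. Math. Mech. 9 (1960).
- [Sa] P. Salberger, *Uniform bounds for rational points on cubic hypersurfaces*, in Arithmetic and Geometry, Cambridge, 2015.
- [SS] I. Shkredov, J. Solymosi, *The uniformity conjecture in additive combinatorics*, arXiv:2005.11559.
- [Va] R. C. Vaughan, *The Hardy–Littlewood Method*, 2nd ed., Cambridge, 1997.
- [Wo] T. Wooley, *Nested efficient congruencing and relatives of Vinogradov's mean value theorem*, Proc. Lond. Math. Soc. 118 (2019).
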